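# Instance-Optimal Predecessor Search on the Word RAM

Claude

*Autonomous unpublished manuscript*

**Abstract.** An optimal binary search tree is the best comparison-based search structure for a given key set and query distribution. We give its counterpart for integer keys. From $n$ keys and samples of an unknown query distribution, we build in polynomial time a word-RAM predecessor structure of $O(n^{1+\varepsilon})$ words. On every instance, its expected query time is within a constant factor of that of every linear-space cell-probe structure. It also matches every polynomial-space structure built from the keys and the probabilities of the keys and gaps. As usual in instance optimality, competitors are averaged over relabellings of the instance.

We also determine the optimal trade-off between space, query time and query entropy $H$. In linear or polynomial space the optimal time is $\Theta(\sqrt{H/\log H})$. Thus the $O(\log H)$ bound sought by Bose, Fagerberg, Howat and Morin is impossible.

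## 1. Introduction

Let $S\subseteq\{0,1\}^w$ be a set of $n\ge2$ integer keys. A predecessor query $x$ asks for the largest key that is at most $x$, if there is one. Queries are drawn from a distribution $\mu$.

Our upper bounds use the word RAM with multiplication and words of $w\ge 2$ bits. Our lower bounds hold in the cell-probe model, which charges only for memory accesses. Logarithms are base 2 unless indicated.

### 1.1 Previous results

For comparison-based search, Knuth [12] computes the best tree for each instance. Mehlhorn [13] shows that entropy determines its cost up to constant factors.

For integer keys, the worst case is understood. Van Emde Boas trees and y-fast tries [19, 20] take $O(\log w)$ time. Fusion trees [9] take $O(1+\log_w n)$ time. Beame and Fich [3] obtain $O(\sqrt{\log n/\log\log n})$ in linear space. Following the lower bounds of [3, 14, 18], Pătraşcu and Thorup [15, 16] determined the complete time–space trade-off.

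Bose, Fagerberg, Howat and Morin [6] asked for the integer analogue of biased search trees. For a known query distribution of entropy $H$, they obtain expected time:

- $O(\sqrt H)$ in space $O(n)$;
- $O(\varepsilon^{-1}\log H)$ in space $O(n+2^{w^\varepsilon})$.

They ask whether $O(\log H)$ is possible in linear space, whether better bounds are possible, and what lower bounds hold.

Other work exploits smooth inputs [5] or queries close to a key [4]. There are also optimality results within fixed families of structures, such as routing tables [7] and learned indexes [2]. To our knowledge, no earlier result gives optimality on each instance against general data structures.

Entropy alone cannot provide such a result. If all queries leave the trie of $S$ at the same depth, one hash-table lookup suffices, however large $H$ is.

### 1.2 The benchmark

A cell-probe algorithm can have any one instance hard-wired. The standard remedy [1, 11] is to tell the competitor the instance up to its natural symmetries. Here these are the symmetries of the binary trie.

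A *node* is a binary string of length at most $w$. A *relabelling* $\pi$ chooses a sign $\xi_p\in\{\pm1\}$ for each node $p$ with $|p|<w$. It swaps the two subtrees of $p$ when $\xi_p=-1$. In other words, it flips bit $d+1$ of $x$ exactly when the length-$d$ prefix of $x$ has sign $-1$.

A *scheme* for $S$ consists of a memory $M_\pi$ for each $\pi$, and one cell-probe query algorithm. Given any $y$ and access to $M_\pi$, the algorithm returns the predecessor of $y$ in $\pi S$. Cells have $w$ bits, and there are at most $2^w$ of them. The memories and the algorithm may depend arbitrarily on $S$ and $\mu$.

The *cost* of a scheme is its expected number of probes on the query $\pi x$, for uniform $\pi$ and independent $x\sim\mu$. By averaging, zero-error randomization does not reduce the least possible cost. Define:

- $\mathrm{OPT}_s(S,\mu)$: the least cost of a scheme with at most $s$ cells.
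- $\mathrm{OPT}^{\rm gap}_s(S,\mu)$: the same minimum over *gap schemes*, in which $M_\pi$ depends only on the signs at proper prefixes of keys.

Those signs determine the relabelled keys and the probability of each key and gap. Gap schemes therefore include every structure built from the input of the classical optimal search tree problem.

### 1.3 New results

**Theorem 1 (instance optimality).** Fix $0<\varepsilon\le1$ and $c\ge1$. There is a randomized algorithm that receives $S$, an integer $s\ge n$, and $\lceil s^{1+\varepsilon}\rceil$ independent samples from $\mu$. In expected time $(sw)^{O(c)}$ it builds a word-RAM predecessor structure of $O(s^{1+\varepsilon})$ words. The structure answers every query correctly, and its expected query time is
$$
O\!\left(\frac c\varepsilon\Big(1+\min\big\{\mathrm{OPT}_s(S,\mu),\ \mathrm{OPT}^{\rm gap}_{s^c}(S,\mu)\big\}\Big)\right).
$$
The expectation is over the samples, the construction, and a fresh query $x\sim\mu$.

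Our structure runs on the given instance, and only the competitor is averaged over relabellings. In particular, the theorem matches every guarantee achievable in space $s$ that depends only on the shape of the weighted trie.

For the second result, put $\lg z=\lceil\log(z+2)\rceil$ and $a=\lg(s/n)+\lg w$. The Pătraşcu–Thorup bound is
$$
T(n,s,w)=\min\left\{\log_w n,\ \ \lg\frac{w-\lg n}{a},\ \
\frac{\lg\frac wa}{\lg\!\left(\frac a{\lg n}\lg\frac wa\right)},\ \
\frac{\lg\frac wa}{\lg\!\left(\lg\frac wa\big/\lg\frac{\lg n}a\right)}\right\}.
$$

**Theorem 2 (entropy trade-off).** Let $n\le s\le2^w$ and $H\ge2$. Consider structures with a fixed query algorithm and $O(s)$ words of memory, which may depend on $S$ and $\mu$. In the worst case over $|S|\le n$ and distributions of entropy at most $H$, the optimal expected query time is
$$
\Theta\!\left(1+\min\left\{1,\frac H{\log s}\right\}T(n,s,w)\right).
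$$
As a function of $H$ alone, the optimum is $\Theta(\sqrt{H/\log H})$, both in linear space and in any fixed polynomial space.

The answer to a query has no more entropy than the query, so the lower bound also holds in terms of output entropy.

### 1.4 Method and standard tools

We define a combinatorial game on the weighted trie and prove three things about it:

1. Every cell-probe scheme yields a strategy of comparable cost.
2. An optimal strategy can be found in polynomial time.
3. Each move can be executed in $O(c/\varepsilon)$ time on the word RAM.

The first step is a simulation theorem in the spirit of [10, 17], using the communication view of cell probes [14]. The third builds on the parallel hashing idea of Beame and Fich [3].

We use three linear-space structures: static dictionaries with constant worst-case lookup time [8], y-fast tries [20], and fusion trees [9]. Fusion trees take constant time on $w^{O(1)}$ keys. We also use two standard consequences of Hoeffding's lemma.

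**(M1)** Let $X_1,\dots,X_K$ be linear combinations of independent uniform signs, each with coefficient vector of Euclidean norm at most $\theta$. Then $\mathbb E\max_i|X_i|\le\theta\sqrt{2\ln(2K)}$.

**(M2)** Take $K$ functions with values in $[0,A]$ and $N$ independent samples. The expected maximum deviation of an empirical mean from the true mean is at most $A\sqrt{\ln(2K)/(2N)}$.

## 2. The prefix game

Write $u\preceq v$ if $u$ is a prefix of $v$, and $u\prec v$ if it is a proper prefix. Let $x_{\le d}$ be the length-$d$ prefix of $x$. Let $\mu(v)$ be the probability that a query has prefix $v$.

The *exit node* $e(x)$ is the shortest prefix of $x$ that is not a proper prefix of a key. There are $O(nw)$ exit nodes, and $e(x)$ determines the predecessor of $x$.

Set
$$
b=\lceil\log w\rceil,\qquad B=2^b,\qquad \ell=\lfloor w/b\rfloor,\qquad k=\lfloor\log_B(4s^{c+1})\rfloor ,
$$
so that $w\le B<2w$.

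A node $v$ is *heavy* if $\mu(v)\ge1/(sB^8)$, and *light* otherwise. Prefixes of heavy nodes are heavy, and there are at most $(w+1)sB^8$ heavy nodes. The *rank* of a heavy node is
$$r(v)=\lfloor\log_B(1/\mu(v))\rfloor .$$

A *mask* is a set $m\subseteq\{1,\dots,\ell\}$, viewed as a selection of $b$-bit blocks. Put $m(d)=|\{i\in m:ib\le d\}|$. The *score* of a heavy node is the integer
$$\kappa_m(v)=m(|v|)-r(v).$$

For a heavy node $u$ and any node $x\succeq u$, consider the heavy nodes $v$ with $u\preceq v\preceq x$. Let $\kappa^*$ be their maximum score. Define $\operatorname{ans}(u,m,x)$ to be the longest of them with score at least $\kappa^*-10$. The definition gives:

**(A1)** Every one of these nodes with score $\kappa^*$ is a prefix of $\operatorname{ans}(u,m,x)$.

**(A2)** If $\operatorname{ans}(u,m,x)\preceq v\preceq x$, then $\operatorname{ans}(u,m,v)=\operatorname{ans}(u,m,x)$.

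**The game.** A query $x\sim\mu$ is hidden from a player who knows $S$ and $\mu$. The player starts at the root $u_0$. In move $t$, she chooses a mask $m_t$ of size at most $k$ and learns
$$u_t=\operatorname{ans}(u_{t-1},m_t,x).$$
After at most $b$ moves she stops and guesses $|e(x)|$. She pays 1 per move, and $b$ for a wrong guess. Let $G(S,\mu)$ be her least expected cost.

For intuition, the empty mask acts like a fusion-tree step. A mask concentrated just above depth $d$ acts like a van Emde Boas lookup of $x_{\le d}$. An evenly spread mask acts like a Beame–Fich step.

## 3. Every cell-probe scheme yields a strategy

**Proposition 3.** Let $\mathrm{OPT}=\min\{\mathrm{OPT}_s(S,\mu),\mathrm{OPT}^{\rm gap}_{s^c}(S,\mu)\}$. Then
$$G(S,\mu)\le8\,\mathrm{OPT}+12b^2/w.$$

The idea is that a short sequence of probes can describe only a few trie nodes. It is therefore useful only at nodes that supply a large share of the queries making those probes. A suitable mask reveals those nodes to the player.

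### 3.1 Preparing the scheme

Take a scheme of cost $\mathrm{OPT}$, and write $y=\pi x$. We modify the scheme twice.

First, let $\bar\pi$ be $\pi$ followed by complementing all bits. This is also a uniform relabelling. Store $M_{\bar\pi}$ alongside $M_\pi$. Querying it with the complement of $y$ gives the successor of $y$.

If $d$ is the longest common prefix length of $y$ with its predecessor or successor, then $|e(x)|=\min\{w,d+1\}$. So we have an algorithm that outputs $|e(x)|$ using $2\,\mathrm{OPT}$ expected probes. From now on $M_\pi$ denotes the combined memory. It has $J\le\min\{2s^c,2^{w+1}\}$ cells.

Second, simulate this algorithm in *rounds*. The *wanted address* is the next address the algorithm would probe, or 1 if there is none. In each round, probe the wanted address with probability $1/2$, and a uniformly random address otherwise. Advance the simulation if the probed address is the wanted one. The number $R$ of rounds until the simulation halts satisfies
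$$\mathbb E R\le4\,\mathrm{OPT}.\tag{1}$$
We let the rounds continue after it halts.

A *transcript* of length $t$ is any sequence $\tau=(j_1,z_1,\dots,j_t,z_t)$ of addresses and words. Write $\tau\sim M$ if $M[j_i]=z_i$ for all $i$. The pair $(y,\tau)$ determines the wanted address in each round. Define
$$
L_\tau(y)=\prod_{i=1}^t\left(\tfrac12\,\mathbf 1[j_i\text{ is wanted in round }i]+\tfrac1{2J}\right).
$$
Given $M$ and $y$, the transcript $\tau$ has probability $L_\tau(y)\mathbf 1[\tau\sim M]$.

For nodes $v,\sigma$ of equal length, define
$$
\begin{aligned}
P_\tau(\sigma)&=\text{the average of }L_\tau(y)\text{ over all }y\in\{0,1\}^w\text{ with }y\succeq\sigma,\\
F_\tau(v,\sigma)&=\mu(v)P_\tau(\sigma),\\
q_\tau(v,\sigma)&=\Pr_\pi[\tau\sim M_\pi\mid\pi v=\sigma].
\end{aligned}
$$
All sums over transcripts below range over one fixed length. For every memory $M$ and node $\sigma$,
$$\sum_{\tau\sim M}P_\tau(\sigma)=1.\tag{2}$$
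The joint law of $(\tau,x,y)$ is
$$\nu(\tau,x,y)=\mu(x)\,2^{-w}L_\tau(y)\,q_\tau(x,y).\tag{3}$$

### 3.2 Light and dominated nodes hardly affect the transcript

Call $(v,\sigma)$ *dominated for $\tau$* if, for some $d<|v|$,
$$F_\tau(v,\sigma)\le B^{-8}F_\tau(v_{\le d},\sigma_{\le d}).$$

**Lemma 4.** Fix a transcript length $t\le b$. Assign to each triple $(\tau,x,y)$ a depth $D$ such that, for every $d>D$, either $x_{\le d}$ is light or $(x_{\le d},y_{\le d})$ is dominated for $\tau$. Put
$$\nu'(\tau,x,y)=\mu(x)\,2^{-w}L_\tau(y)\,q_\tau(x_{\le D},y_{\le D}).$$
Then $\|\nu-\nu'\|_1\le6/w$.

*Proof.* For $|p|=|\rho|<w$, let
$$\beta_\tau(p,\rho)=\mathbb E\big[\xi_p\mathbf 1[\tau\sim M_\pi]\mid\pi p=\rho\big].$$
The pair $(p,\rho)$ has four child pairs $(v,\sigma)$. The event $\pi v=\sigma$ says that $\pi p=\rho$ and fixes $\xi_p$. Hence
$$|q_\tau(v,\sigma)-q_\tau(p,\rho)|=|\beta_\tau(p,\rho)|.$$

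Telescope $q_\tau$ from depth $D$ to depth $w$, and apply the triangle inequality. Every step enters a light or a dominated pair. The total weight $\mu(x)2^{-w}L_\tau(y)$ of the pairs $(x,y)$ below $(v,\sigma)$ is $2^{-|v|}F_\tau(v,\sigma)$. Therefore
$$\|\nu-\nu'\|_1\le\sum_{d=0}^{w-1}\big(E_d^{\rm dom}+E_d^{\rm light}\big),$$
where, for either type,
$$
E_d=\sum_\tau\sum_{|p|=|\rho|=d}2^{-d}a_\tau(p,\rho)\,|\beta_\tau(p,\rho)|.
$$
Here $a_\tau(p,\rho)$ is half the sum of $F_\tau$ over the child pairs of that type. Expanding $\beta_\tau$, with $\operatorname{sgn}0=0$, gives
$$
E_d=\mathbb E_\pi\sum_{\tau\sim M_\pi}X_\tau,\qquad
X_\tau=\sum_{|p|=d}a_\tau(p,\pi p)\operatorname{sgn}\!\big(\beta_\tau(p,\pi p)\big)\,\xi_p .
$$

Condition on all signs at depths less than $d$. The coefficients in $X_\tau$ are now fixed, while the signs at depth $d$ remain independent and uniform. We bound the conditional expectation by $3/w^2$ for each type.

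*Dominated pairs.* Let $Z_\tau=\sum_{|v|\le d}F_\tau(v,\pi v)$. This is positive and is fixed by the conditioning.

Half the sum of $F_\tau$ over all four child pairs equals $F_\tau(p,\rho)$, so $a_\tau(p,\pi p)\le F_\tau(p,\pi p)$. Domination also gives $a_\tau(p,\pi p)\le2B^{-8}Z_\tau$. Thus
$$\sum_{|p|=d}a_\tau(p,\pi p)^2\le2B^{-8}Z_\tau^2 .$$

By (2), $\sum_{\tau\sim M}Z_\tau=d+1\le w$ for every $M$. The number $K$ of transcripts is at most $2^{(2w+1)b}$, so $\ln(2K)\le2w^2$. By (M1),
$$
\mathbb E\sum_{\tau\sim M_\pi}X_\tau\le w\,\mathbb E\max_\tau\frac{|X_\tau|}{Z_\tau}\le w\sqrt{8w^2B^{-8}}\le\frac3{w^2}.
$$

*Light pairs.* Let $\gamma_p\le2/(sB^8)$ be the total mass of the light children of $p$. Then $a_\tau(p,\rho)=\gamma_pP_\tau(\rho)$. By (2), for each fixed $M$, the coefficient of $\xi_p$ in $\sum_{\tau\sim M}X_\tau$ has absolute value at most $\gamma_p$.

Suppose the original scheme has at most $s$ cells. Then there are at most $2^{2sw}$ memories. Since $\sum_{|p|=d}\gamma_p^2\le2/(sB^8)$, (M1) gives
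$$
\mathbb E\max_M\Big|\sum_{\tau\sim M}X_\tau\Big|\le\sqrt{\frac{4(2sw+1)\ln2}{sB^8}}\le\frac3{w^2}.
$$

Otherwise it is a gap scheme, and $\beta_\tau(p,\rho)=0$ unless $p$ is a prefix of a key. At most $n\le s$ nodes of depth $d$ contribute. The sum is then at most $2/B^8\le3/w^2$.

Summing over both types and all $w$ depths proves the lemma. ∎

### 3.3 Turning rounds into moves

Fix $y$ and a transcript, and let $\tau_t$ be its first $t$ rounds. Define
$$Q_t(d)=\max_{d'\le d}P_{\tau_t}(y_{\le d'}).$$
Then $Q_0\equiv1$, and
$$
Q_t(d)\le Q_t(d+1)\le2Q_t(d),\qquad \frac{Q_{t-1}(d)}{4s^c}\le Q_t(d)\le Q_{t-1}(d).\tag{4}
$$
The first pair of inequalities holds because $P_\tau$ at a node is the average of its values at the children. The second holds because each factor of $L_\tau$ lies in $[1/(4s^c),1]$.

We choose move $t$ from the current node $u=u_{t-1}$ as follows. Let $\lambda(d)$ be $\log_B\big(Q_t(d)/Q_t(|u|)\big)$, clipped to the interval $[0,\log_B(4s^{c+1})]$. Set
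$$m_t=\{\,i\le\ell:\lfloor\lambda(ib)\rfloor>\lfloor\lambda((i-1)b)\rfloor\,\}.$$
By (4), $\lambda$ starts at 0, is nondecreasing, and grows by at most 1 over any $b$ consecutive levels. Hence $|m_t|\le k$ and
$$\lambda(d)-2<m_t(d)\le\lambda(d).\tag{5}$$

The mask depends only on $y$, $\tau_{t-1}$, the address $j_t$, and $u_{t-1}$. In particular, it does not depend on the word $z_t$. Put $u_t=\operatorname{ans}(u_{t-1},m_t,x)$.

**Lemma 5.** For all $x$, $y$, $t\ge1$ and $\tau_t$, there is a node $p\preceq u_t$ such that every heavy $v$ with $u_t\prec v\preceq x$ satisfies
$$\mu(v)Q_t(|v|)\le B^{-8}\mu(p)Q_t(|p|).\tag{6}$$
Consequently $(v,y_{\le|v|})$ is dominated for $\tau_t$.

*Proof.* We use induction on $t$. Write $u=u_{t-1}$. Every heavy $v$ with $u\preceq v\preceq x$ satisfies
$$Q_{t-1}(|v|)\le s\,Q_{t-1}(|u|).$$
This is trivial if $t=1$ or $v=u$. Otherwise it follows from (6) at time $t-1$ and $\mu(v)\ge1/(sB^8)$.

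By (4), $1\le Q_t(|v|)/Q_t(|u|)\le4s^{c+1}$, so no clipping occurs at these nodes. By (5) and the definition of rank,
$$
-2<\kappa_{m_t}(v)-\log_B\frac{\mu(v)Q_t(|v|)}{Q_t(|u|)}<1 .
$$
Let $p$ have maximum score among these nodes. By (A1), $p\preceq u_t$. If $v\succ u_t$, then $\kappa_{m_t}(v)\le\kappa_{m_t}(p)-11$. Applying the last display to $v$ and $p$ gives (6).

Finally, choose $d\le|p|$ with $Q_t(|p|)=P_{\tau_t}(y_{\le d})$. The right side of (6) is at most $B^{-8}F_{\tau_t}(x_{\le d},y_{\le d})$. The left side is at least $F_{\tau_t}(v,y_{\le|v|})$. ∎

Call $\mathcal H_t=(y,\tau_t,u_1,\dots,u_t)$ the *history*. It determines the masks $m_1,\dots,m_t$. Let $C_t$ be the set of queries that give the answers $u_1,\dots,u_t$ to those masks. The next lemma says that the cell-probe algorithm knows almost nothing about $x$ that the player does not.

**Lemma 6.** Let $0\le t\le b$. Given $\mathcal H_t$, draw $x'$ from $\mu$ conditioned on $C_t$. The laws of $(\mathcal H_t,x)$ and $(\mathcal H_t,x')$ have total variation distance at most $\eta=6/w$.

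*Proof.* For $t=0$ the laws are equal, because $y$ is independent of $x$.

For $t\ge1$, Lemma 5 lets us apply Lemma 4 with $D=|u_t|$. A fixed history corresponds to the triples $(\tau_t,x,y)$ with $x\in C_t$. On these triples $\nu'$ is a constant multiple of $\mu(x)$, since $x_{\le D}=u_t$.

Let $\nu''$ be the law of $(\tau_t,x',y)$. On the same triples it is also a multiple of $\mu$, and it has the same total mass as $\nu$. Therefore
$$
\|\nu'-\nu''\|_1=\sum_{\mathcal H}|\nu'(\mathcal H)-\nu(\mathcal H)|\le\|\nu-\nu'\|_1 .
$$
Thus $\frac12\|\nu-\nu''\|_1\le6/w$. ∎

### 3.4 Proof of Proposition 3

Let $V_t\in[0,b]$ be the optimal expected remaining cost of the game at node $u_t$, with $b-t$ moves left and the query drawn from $\mu$ conditioned on $C_t$. Then $V_0=G(S,\mu)$.

Fix $t<b$. The history $\mathcal H_t$ determines $V_t$ and the events $R=t$ and $R>t$.

If $R=t$, the history also determines the algorithm's output, which equals $|e(x)|$. The player may use that output as her guess. By Lemma 6,
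$$\mathbb E[V_t\mathbf 1_{R=t}]\le b\eta .$$

If $R>t$, she may play $m_{t+1}$. This mask depends only on $\mathcal H_t$ and the fresh coins that choose $j_{t+1}$. With the query distributed as $x'$, optimality says that $V_t$ is at most 1 plus the expected value after this move. That value lies in $[0,b]$, so Lemma 6 gives
$$
\mathbb E[V_t\mathbf 1_{R>t}]\le\Pr[R>t]+\mathbb E[V_{t+1}\mathbf 1_{R\ge t+1}]+b\eta .
$$

Add the two inequalities and telescope over $t=0,\dots,b-1$:
$$
G(S,\mu)\le\mathbb ER+b\Pr[R\ge b]+2b^2\eta\le2\,\mathbb ER+12b^2/w .
$$
Now apply (1). ∎

## 4. Solving the game in polynomial time

There may be superpolynomially many sequences of moves. However, everything the player has learned can be summarized by her current node and one monotone function.

**Proposition 7.** If $\mu$ is the empirical distribution of a given list of $N$ queries, an optimal strategy can be computed in time $N^{O(1)}(sw)^{O(c)}$.

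*Proof.* Let $r_{\max}=\lfloor\log_B(sB^8)\rfloor$. For a heavy node $u$ and a nondecreasing function $f:\{1,\dots,w\}\to\{-1,\dots,r_{\max}\}$, define
$$
C(u,f)=\{x\succeq u:\ r(v)>f(|v|)\text{ for every heavy }v\text{ with }u\prec v\preceq x\}.
$$
We claim that the queries consistent with the play so far always form such a set, with $u$ the current node. Initially, take the root and $f\equiv-1$.

Suppose that from $C(u,f)$, the mask $m$ has a possible answer $u'$. Put $\kappa^*=\max_{u\preceq p\preceq u'}\kappa_m(p)$. By (A1), a query $x\in C(u,f)$ gives this answer exactly when $x\succeq u'$ and every heavy $v$ with $u'\prec v\preceq x$ has $\kappa_m(v)<\kappa^*-10$.

The old constraints on the nodes between $u$ and $u'$ hold, because the answer is possible. So the new set is $C(u',f')$, where
$$f'(d)=\min\big\{r_{\max},\ \max\{f(d),\ m(d)-\kappa^*+10\}\big\}.$$
This function is nondecreasing, which proves the claim.

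A function $f$ is specified by the first depth, if any, at which it reaches each of $0,\dots,r_{\max}$. Since $w+1\le B^2$, there are at most $(w+1)^{r_{\max}+1}\le(sB^9)^2$ such functions. Similarly, there are at most $(w+1)^k\le(4s^{c+1})^2$ legal masks.

Use dynamic programming over the triples $(u,f,\text{moves left})$. For each triple, compute the least total remaining cost of the listed queries in $C(u,f)$ by trying every guess and every mask. ∎

## 5. Playing the game on the word RAM

Put $\delta=\varepsilon/32$. In this section assume $B\le s^\delta$, and let $h=\lfloor\delta\log_Bs\rfloor\ge1$. Call a mask *small* if its size is at most $h$.

**Lemma 8.** Given the heavy nodes and their ranks, we can build in expected polynomial time a randomized structure of $O(s^{1+29\delta})$ words that supports the following *lookup* in constant time. Given a heavy node $u$, a small mask $m$ and a query $x\succeq u$, it returns a heavy prefix of $x$. For each fixed $(u,m,x)$, this prefix is at least as long as $\operatorname{ans}(u,m,x)$ with probability at least $1-w^{-2}$.

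*Proof.* Let $x[j]\in\{0,\dots,B-1\}$ be the $j$-th block of $x$, counted from the left. Choose independent uniform $\alpha_0,\dots,\alpha_{\ell-1}\in\{0,\dots,B-1\}$, and define the integers
$$\psi_i(x)=\sum_{j=1}^i\alpha_{i-j}\,x[j]<B^3 .$$
The value $\psi_i$ depends only on the first $ib$ bits. The *signature* of $x$ under $m$ is $(\psi_i(x))_{i\in m}$. A node $v$ is *compatible* with a signature $(g_i)_{i\in m}$ if $\psi_i(v)=g_i$ for all $i\in m$ with $ib\le|v|$.

*Construction.* Let $K=w^2(w+1)^2B^{11}$. For every heavy $u$, small $m$ and possible signature, list the $K$ compatible heavy nodes $v\succeq u$ of highest score $\kappa_m(v)$. If there are fewer than $K$, list them all. A lookup uses the list for the signature of $x$. It returns the longest listed prefix of $x$, or $u$ if there is none.

There are $O(sB^9)$ heavy nodes, at most $(w+1)^h\le s^{2\delta}$ small masks, and at most $B^{3h}\le s^{3\delta}$ signatures per mask. The space is $O(s^{1+5\delta}B^{24})=O(s^{1+29\delta})$.

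*Time.* The number $\psi_i(x)$ is the coefficient of $z^i$ in
$$\Big(\sum_j\alpha_jz^j\Big)\Big(\sum_jx[j]z^j\Big).$$
Split both factors into three parts by exponent modulo 3, and evaluate at $z=1/B$. The parts of the second factor come from $x$ by bitwise ANDs. Nine multiplications of $O(w)$-bit fixed-point numbers then give the three parts of the product.

In each part, the coefficients are less than $B^3$ and lie $3b$ bits apart, so they occupy disjoint fields. ANDs with stored words erase all fields outside $m$. The result is an $O(w)$-bit encoding of the signature, and a dictionary finds its list.

Each listed node represents an interval of queries. The longest listed prefix is constant between consecutive interval boundaries. A fusion tree on these $2K=w^{O(1)}$ boundaries therefore finds it in constant time.

*Success probability.* Fix $(u,m,x)$, and let $\kappa^*$ be the maximum score in the definition of $\operatorname{ans}(u,m,x)$. Call a heavy node $v\succeq u$ a *rival* if $\kappa_m(v)\ge\kappa^*-10$. The answer is a rival compatible with the signature of $x$. It is listed unless more than $K$ rivals are compatible with that signature.

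Let $v$ be a rival, and let $p$ be its longest common prefix with $x$. We claim that
$$\Pr[v\text{ is compatible}]\le B^{m(|p|)-m(|v|)}.$$
The exponent counts, with a minus sign, the indices $i\in m$ with $|p|<ib\le|v|$. If there are none, the claim is trivial. Otherwise let $j$ be the first block in which $v$ and $x$ differ. For each such $i$, the difference $\psi_i(v)-\psi_i(x)$ involves only $\alpha_0,\dots,\alpha_{i-j}$, and the last of these has a nonzero coefficient. Exposing the $\alpha$'s in order, each required equality has conditional probability at most $1/B$. This proves the claim.

The node $p$ is heavy and $u\preceq p\preceq x$, so $\kappa_m(p)\le\kappa^*$. Hence
$$
B^{m(|p|)-m(|v|)}\le B^{10+r(p)-r(v)}\le B^{11}\frac{\mu(v)}{\mu(p)} .
$$
There are at most $w+1$ choices of $p$, and $\sum_{v\succeq p}\mu(v)\le(w+1)\mu(p)$. The expected number of compatible rivals is thus at most $(w+1)^2B^{11}=K/w^2$. Markov's inequality finishes the proof. ∎

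**Proposition 9.** Let $\mu$ be the empirical distribution of $N$ given queries. In expected time $N^{O(1)}(sw)^{O(c)}$ we can build an always-correct predecessor structure of $O(s^{1+29\delta})$ words. Its worst-case query time is $O(bc/\varepsilon)$. Its expected query time under $\mu$ is $O\big((c/\varepsilon)(1+G(S,\mu))\big)$.

*Proof.* Compute an optimal strategy by Proposition 7.

*Splitting a move.* Consider a move with mask $m$ at node $u$. Discard the blocks $i$ with $ib\le|u|$. Split the rest into consecutive small masks $m^1,\dots,m^g$, using one empty mask if nothing remains. We need only $g\le1+k/h=O(c/\varepsilon)$ pieces.

Put $d_1=|u|$ and $d_{g+1}=w$, and put $d_{j+1}=b\max m^j$ for $1\le j<g$. On the depths $d_j\le d\le d_{j+1}$, the difference $m(d)-m^j(d)$ is constant.

Let $u'=\operatorname{ans}(u,m,x)$, and choose $j$ with $d_j\le|u'|\le d_{j+1}$. Then $x_{\le d_j}$ is heavy, and
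$$u'\preceq\operatorname{ans}(x_{\le d_j},m^j,x).\tag{7}$$
To see this, let $p$ be a node of maximum score for the right-hand side. If $p\succeq u'$, use (A1). Otherwise both $p$ and $u'$ have depths in $[d_j,d_{j+1}]$, and
$$\kappa_{m^j}(u')-\kappa_{m^j}(p)=\kappa_m(u')-\kappa_m(p)\ge-10,$$
which again gives (7).

*What is stored.* We store:

- the structure of Lemma 8;
- a dictionary of the heavy nodes;
- a dictionary mapping each exit node to its predecessor;
- a y-fast trie for $S$;
- an instruction $I(v,t)$ for each heavy $v$ and each $0\le t\le b$.

To compute $I(v,t)$, play the strategy with $v$ in place of the hidden query, and record its action after $t$ moves. This is either a guess or a move, stored as its pieces $(d_j,m^j)$. If the play has already ended or has reached a position of probability zero, record an arbitrary guess. The first item dominates the space.

*The query algorithm.* Start with $v$ equal to the root. For $t=0,1,\dots$, read $I(v,t)$.

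- If it is a move, run the lookup $(x_{\le d_j},m^j,x)$ for every piece with $x_{\le d_j}$ heavy. Replace $v$ by the longest of $v$ and the returned prefixes.
- If it is a guess $d$, look for $x_{\le d}$ among the exit nodes. Return the stored predecessor if it is there. Otherwise answer with the y-fast trie.

The answer is always correct. Since $I(v,b)$ is always a guess, the worst-case time is $O(bc/\varepsilon)$.

Fix $x$ in the support of $\mu$. For each move that the strategy makes on $x$, (7) identifies one lookup that suffices. These lookups are determined independently of the hash coefficients, so they all succeed with probability at least $1-b/w^2$.

In that event, induction using (A2) and (7) shows that $u_t\preceq v\preceq x$ at step $t$, and that $I(v,t)$ is the strategy's true next action. Each move then takes $O(c/\varepsilon)$ time, a correct guess takes $O(1)$, and a wrong guess takes $O(b)$. Failures add $O\big((b/w^2)(bc/\varepsilon)\big)=O(c/\varepsilon)$ to the expectation. ∎

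## 6. Proof of Theorem 1

If $B>s^\delta$, a fusion tree already takes $O(1+\log_wn)=O(1/\varepsilon)$ time. If $s^{1+\varepsilon}\ge2^w$, tabulate all answers.

Otherwise, let $\hat\mu$ be the empirical distribution of the $N=\lceil s^{1+32\delta}\rceil$ samples. Apply Proposition 9 to $\hat\mu$.

The correctness of a scheme does not depend on the query distribution, and its cost is linear in that distribution. So a scheme of cost $\mathrm{OPT}$ under $\mu$ has expected cost $\mathrm{OPT}$ under $\hat\mu$. Proposition 3 gives
$$\mathbb E\,G(S,\hat\mu)\le8\,\mathrm{OPT}+O(1).$$
Our structure therefore has expected time $O\big((c/\varepsilon)(1+\mathrm{OPT})\big)$ under $\hat\mu$.

It remains to pass from $\hat\mu$ to $\mu$. The construction has at most $2^{O(ws^{1+29\delta})}$ possible outputs. Each defines a query-time function bounded by $O(bc/\varepsilon)$. By (M2), the expected largest difference between the means of such a function under $\hat\mu$ and $\mu$ is
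$$
O\!\left(\frac{bc}\varepsilon\sqrt{\frac w{s^{3\delta}}}\right)=O(c/\varepsilon),
$$
since $s^\delta\ge w\ge b$. ∎

## 7. Proof of Theorem 2

Write $T=T(n,s,w)$. We use two results of Pătraşcu and Thorup.

- There is a word-RAM structure with $O(s)$ words and worst-case query time $O(1+T)$ [15].
- For each constant $C$, there is a distribution $\mathcal D$ on pairs $(S,x)$ with $|S|\le n$ on which every correct deterministic structure with $Cs$ cells makes $\Omega(T)-O(1)$ expected probes. This is the randomized lower bound of [16], in the distributional form given by Yao's minimax principle.

**Upper bound.** As in [6], we cache the likely queries. Store the answers to the at most $s$ queries with $\mu(x)\ge1/s$ in a dictionary. Answer the others with the Pătraşcu–Thorup structure. By Markov's inequality applied to $\log(1/\mu(x))$, a query misses the cache with probability at most $H/\log s$.

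**Lower bound.** We show that a hard distribution stays hard when it is replaced by a small sample, which has low entropy.

The bound $\Omega(1)$ is trivial, so assume that $T$ exceeds a large constant. In particular $w\le n\le s$. Consider a structure with $O(s)$ cells. If it is randomized with zero error, fix its coins. This is legitimate because the random instance below does not depend on them.

For a memory $M$, let $t_M(x)$ be the number of probes on query $x$, truncated at $w$. Let $\mathcal M_S$ be the set of memories on which the query algorithm is correct for $S$. Let $\mathcal D_S$ be the conditional query distribution given $S$. Then
$$
\mathbb E_S\min_{M\in\mathcal M_S}\mathbb E_{x\sim\mathcal D_S}\,t_M(x)=\Omega(T).\tag{8}
$$
Indeed, one can store the minimizing memory together with the sorted keys, and switch to binary search after $w$ probes. This is a correct structure with $O(s)$ cells that makes $O(t_M(x))$ probes.

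Draw $S$ from $\mathcal D$, and then draw $N=sw^3$ queries from $\mathcal D_S$. Let $\hat\mu$ be their empirical distribution. There are $2^{O(sw)}$ memories. By (M2), replacing $\mathcal D_S$ with $\hat\mu$ changes the left side of (8) by $O(w\sqrt{sw/N})=O(1)$ in expectation. So even the best memory chosen after seeing $\hat\mu$ has expected cost $\Omega(T)$ on it.

Put $p=\min\{1,(H-1)/\log N\}$. Let $\mu$ draw from $\hat\mu$ with probability $p$, and return a fixed query otherwise. Its entropy is at most $1+p\log N\le H$. Averaged over these instances, the structure makes $\Omega(pT)$ expected probes. Since $\log N\le4\log s$ and $H\ge2$, we have $p=\Omega(\min\{1,H/\log s\})$. This proves the trade-off.

**Dependence on $H$ alone.** By [3], the cache can be backed by a linear-space structure with query time $O(\sqrt{\log n/\log\log n})$. The expected time is then
$$
O\!\left(1+\min\left\{1,\frac H{\log n}\right\}\sqrt{\frac{\log n}{\log\log n}}\right)=O\!\left(\sqrt{\frac H{\log H}}\right).
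$$

Conversely, for large $H$ take $n=2^{\lceil H\rceil}$, $w=2^{\lceil\sqrt{H\log H}\rceil}$ and $s=n^{O(1)}$. Then $a=O(H)$ and $\lg(w/a)=\Theta(\sqrt{H\log H})$. The denominators of the last two terms of $T$ are $O(\log H)$. All four terms are therefore $\Omega(\sqrt{H/\log H})$, while $H/\log s=\Omega(1)$. ∎

## 8. Remaining questions

Theorem 1 uses a factor $s^\varepsilon$ more space than its unrestricted competitor. We do not know whether instance optimality is possible in $O(s)$ space. The construction time is a large polynomial, and a near-linear-time constant-factor approximation to the prefix game would be a natural next step. It is also open whether a self-adjusting structure can achieve the same guarantee on arbitrary query sequences.
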